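\documentclass[letterpaper,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[$f$ self-shrinkers of genus zero]{Classification of genus zero self-shrinkers to the degree-one curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a symmetric, odd, homogeneous of degree one function of the principal curvatures with $\partial_i f>0$. We show that every properly embedded surface of genus zero in $\R^3$ satisfying $f(\kappa_1,\kappa_2)+\frac12X\cdot N=0$ is a plane, a round sphere or a round cylinder. For the mean curvature this is Brendle's theorem. There is no restriction on the size of the nonlinearity of $f$, or on the curvature, the area growth or the ends of the surface. The main step is a two-piece property for $f$ self-shrinkers of any dimension. Oddness cannot be dropped: arbitrarily close to every odd $f$ there are curvature functions which admit non-round embedded self-shrinking spheres.
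\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a properly embedded surface in $\R^3$ with position vector $X$, unit normal $N$ and mean curvature $H$, and suppose that
\[
H+\tfrac12X\cdot N=0 .
\]
Such self-shrinkers model the singularities of the mean curvature flow (MCF), by Huisken's monotonicity formula \cite{H}. Wang in \cite{W} proves that a conical end of $\Sigma$ is determined by its cone. Brendle in \cite{B} settles two conjectures of Ilmanen by proving that if $\Sigma$ has genus zero, then it is a plane, a round sphere or a round cylinder. He solves a Plateau problem for the Gaussian area on each side of $\Sigma$ and uses the stability inequality to see that a plane through the origin cuts $\Sigma$ into at most two pieces (compare \cite{R}). In genus zero this prevents $H$ from changing sign, and the classification of mean convex self-shrinkers in \cite{H} and \cite{CM} finishes the proof.

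Andrews in \cite{A1} replaces $H$ by a symmetric, increasing, homogeneous of degree one function $f$ of the principal curvatures. The family $\{\sqrt{-t}\,\Sigma\}_{t<0}$ solves the flow $\partial_tX^\perp=fN$ exactly when
\begin{equation}\label{shr}
f(\kappa_1,\dots,\kappa_n)+\tfrac12X\cdot N=0 .
\end{equation}
Guo in \cite{G} extends Wang's theorem to these $f$ self-shrinkers when the nonlinearity of $f$ along the cone is small. This leaves the question of which $f$ self-shrinkers actually exist, and in particular whether an embedded sphere can form a conical singularity when $f$ is far from $H$. The classification results known to us all assume something about the curvature of $\Sigma$, such as convexity, a positive speed or a pinching inequality (see \cite{A2}, \cite{M}, \cite{ALM2}, \cite{GLW}, \cite{ASZ}).

This paper proves Brendle's theorem for every odd $f$. Oddness means that the flow does not depend on the choice of $N$; it is the condition under which the avoidance principle and the preservation of embeddedness are obtained in \cite{ALM1}. Equation (\ref{shr}) has in general no variational structure, so we have no Plateau problem, stability inequality or weighted integration by parts. Nor can we use concavity, since an odd concave function is linear. Instead we apply the maximum principle to
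\begin{equation}\label{hyp}
\frac{|X-Y|^2}{(X\cdot e)(Y\cdot e)},
\end{equation}
which is an increasing function of the hyperbolic distance in the half-space $\{X\cdot e>0\}$. For the MCF, conformal changes of this kind appear in Ilmanen's localized avoidance principle (see \cite[Appendix C]{CCMS}) and in the work of Naff and Zhu \cite{NZ}, and a half-space intersection property is proved in \cite{CHHW}. The observation needed for a nonlinear $f$ is that, at a minimum of (\ref{hyp}), the whole second fundamental forms at $X$ and $Y$ can be compared with no error term. The resulting inequality is exactly borderline for (\ref{shr}). Thus we must show that the minimum is attained although $\Sigma$ is arbitrary at infinity, and then treat the case of equality.

Section 2 contains the definitions and the statements, of which Theorem \ref{main} is the principal one.

In Section 3, we prove the two-piece property in all dimensions.

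In Section 4, we follow \cite{B} to deduce that a non-flat $f$ self-shrinker of genus zero has positive speed (see Proposition \ref{star}), and then classify such surfaces (see Proposition \ref{pos}). The pinching computation there is of the type found in \cite{A2} and \cite{ALM2}, whose results cover the compact case. For the noncompact case we derive a priori growth estimates, which replace the integral estimates of \cite{CM}.

In Section 5, we show by shooting that the theorem fails without oddness. For the MCF, shooting produces non-round self-shrinking spheres which are only immersed \cite{D}; ours are embedded.

\section{Assumptions and main results}

Throughout, $n\ge2$. Hypersurfaces are of class $C^2$, are nonempty, have no boundary, and are not assumed to be connected. The second fundamental form is $A(V,W)=-D_VN\cdot W$, and symmetric forms are identified with matrices through orthonormal bases.

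\begin{defn}[Curvature functions]
A \emph{curvature function} is a symmetric function $f:\R^n\to\R$, positively homogeneous of degree one, which is smooth and satisfies $\partial_if>0$ on $\R^n\setminus\{0\}$. It is \emph{odd} if $f(-\kappa)=-f(\kappa)$.
\end{defn}

By homogeneity, there is $\lambda\in(0,1]$ with
\begin{equation}\label{ell}
\lambda\le f_i:=\partial_if\le\lambda^{-1}.
\end{equation}
For a symmetric matrix $S$, let $F(S)$ be the value of $f$ on its eigenvalues. Then $F$ is smooth away from $0$, and (\ref{ell}) gives
\begin{equation}\label{pucci}
\cM(T)\le F(S+T)-F(S)\le-\cM(-T),\qquad \cM(T):=\lambda\tr T^+-\lambda^{-1}\tr T^-,
\end{equation}
where $T^\pm\ge0$ are the positive and negative parts of $T$. In particular, $F$ is monotone and Lipschitz.

\begin{defn}[$f$ self-shrinker]
An oriented hypersurface $\Sigma^n\subset\R^{n+1}$ is an \emph{$f$ self-shrinker} if it satisfies (\ref{shr}).
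\end{defn}

\begin{defn}[Genus zero]
As in \cite{B}, a surface has \emph{genus zero} if any two loops in it have intersection number zero mod $2$. This includes every open subset of $S^2$, with any number of ends.
\end{defn}

\begin{thm}[Self-shrinkers of genus zero]\label{main}
Let $f$ be an odd curvature function on $\R^2$, and let $\Sigma\subset\R^3$ be a properly embedded $f$ self-shrinker of genus zero. Then $\Sigma$ is a plane through the origin, the sphere of radius $\sqrt{2f(1,1)}$ about the origin, or a cylinder of radius $\sqrt{2f(0,1)}$ about a line through the origin.
\end{thm}

\begin{thm}[Two-piece property]\label{two}
Let $f$ be an odd curvature function on $\R^n$, and let $\Sigma\subset\R^{n+1}$ be a properly embedded $f$ self-shrinker. Then for every unit vector $e$, the set $\Sigma\cap\{X\cdot e>0\}$ has at most one component. In particular, $\Sigma$ is connected, and any two properly embedded $f$ self-shrinkers intersect.
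\end{thm}

\begin{thm}[Failure without oddness]\label{fail}
Let $f_0$ be an odd curvature function on $\R^2$. Let $g$ be symmetric, positively homogeneous of degree one and smooth away from $0$, with $g(1,1)+g(-1,-1)>0$. Then for all small $\varepsilon>0$, the curvature function $f=f_0+\varepsilon g$ admits a smooth embedded $f$ self-shrinker in $\R^3$ which is diffeomorphic to $S^2$ but not round.
\end{thm}

\begin{rem}
An odd curvature function in any dimension is $H+\tr(A^3)/|A|^2$. For $n=2$, take a smooth, even, positive function $\Phi$ on $\R$ which is constant near infinity and satisfies $|\Phi'|<1$ and $\Phi(x)>x\Phi'(x)$. Then $\{\kappa_1+\kappa_2=\Phi(\kappa_2-\kappa_1)\}$ is the level set $\{f=1\}$ of an odd curvature function. So $\lambda$ can be arbitrarily small, and $f$ can agree with speeds such as $|A|$, $\sqrt K$ or $K/H$ on any closed subcone of the open positive cone. Theorem \ref{fail} applies, for instance, to the convex speed $H+\varepsilon|A|$.
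\end{rem}

\begin{rem}
Suppose that rescalings of an embedded two-sphere moving by an odd $f$ converge in $C^2_{\mathrm{loc}}$, with multiplicity one, to a properly embedded $f$ self-shrinker. The limit has genus zero, so by Theorem \ref{main} it is a plane, a sphere or a cylinder. In particular, it cannot be asymptotic to a non-flat cone. We do not claim that every singularity of these flows is self-similar.
\end{rem}

\section{Hyperbolic distance between two pieces of an $f$ self-shrinker in a half-space}

In this section $f$ is odd and $\Sigma^n$ is a properly embedded $f$ self-shrinker. For $X\in\Sigma$ and $\xi\in\R^{n+1}$, write $A^\xi_X=(\xi\cdot N)A$, evaluated at $X$. Since $F(cS)=cF(S)$ for all real $c$, equation (\ref{shr}) reads
\begin{equation}\label{vec}
F(A_X^\xi)=-\tfrac12X\cdot\xi^\perp ,
\end{equation}
where $\xi^\perp$ is the normal component of $\xi$.

Fix a unit vector $e$. For $\epsilon\ge0$, put
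\[
h(X)=X\cdot e,\qquad u(X)=h(X)-\epsilon|X|^2,\qquad Z_\epsilon(X,Y)=\log\frac{|X-Y|^2}{u(X)u(Y)} .
\]
Here $X\ne Y$ lie in $\{u>0\}$, which is a half-space if $\epsilon=0$ and a ball otherwise. Let
\[
d=|X-Y|,\qquad \omega=\frac{X-Y}{d},\qquad \cR V=V-2(V\cdot\omega)\omega ,
\]
and denote the two Euclidean gradients of $Z_\epsilon$ by
\[
\xi=D_XZ_\epsilon=\frac{2\omega}d-\frac{Du(X)}{u(X)},\qquad
\eta=D_YZ_\epsilon=-\frac{2\omega}d-\frac{Du(Y)}{u(Y)} .
\]

\begin{lem}\label{calc}
We have
\begin{gather}
u(Y)\,\eta=u(X)\,\cR\xi,\qquad u(X)^2|\xi|^2=1+4\exp(-Z_\epsilon),\label{refl}\\
X\cdot\xi+Y\cdot\eta=\epsilon\Big(\frac{|X|^2}{u(X)}+\frac{|Y|^2}{u(Y)}\Big).\label{scale}
\end{gather}
If $V\cdot\xi=0$ and $s\in\R$, the Euclidean second derivative of $Z_\epsilon$ in the direction $(V,s\cR V)$ equals
\begin{equation}\label{hess}
c_s|V|^2,\qquad\text{where}\quad c_s=2\Big(\frac{(1-s)^2}{d^2}+\frac{\epsilon}{u(X)}+\frac{\epsilon s^2}{u(Y)}\Big).
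\end{equation}
\end{lem}

\begin{proof}
The vector $Du(X)-Du(Y)$ is parallel to $\omega$, so $u(X)\xi$ and $u(Y)\eta$ have the same component orthogonal to $\omega$. Their components along $\omega$ add up to
\[
\tfrac2d\big(u(X)-u(Y)\big)-\big(Du(X)+Du(Y)\big)\cdot\omega,
\]
which vanishes because $u$ is quadratic. This is the first identity in (\ref{refl}). The second follows from
\[
d\,Du(X)\cdot\omega=u(X)-u(Y)-\epsilon d^2,\qquad |Du|^2=1-4\epsilon u,
\]
and (\ref{scale}) follows from $X\cdot Du=u-\epsilon|X|^2$.

Write $V=V'+a\omega$ with $V'\perp\omega$. Then $V-s\cR V=(1-s)V'+(1+s)a\omega$, so the term $\log|X-Y|^2$ contributes
\[
\frac2{d^2}\Big((1-s)^2|V'|^2-(1+s)^2a^2\Big)
\]
to the second derivative. From $V\cdot\xi=\cR V\cdot\eta=0$ we get
\[
\frac{Du(X)\cdot V}{u(X)}=\frac{Du(Y)\cdot\cR V}{u(Y)}=\frac{2a}d .
\]
Hence $-\log u(X)-\log u(Y)$ contributes
\[
\frac{4(1+s^2)a^2}{d^2}+2\epsilon\Big(\frac1{u(X)}+\frac{s^2}{u(Y)}\Big)|V|^2 .
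\]
The sum is (\ref{hess}).
\end{proof}

The point of (\ref{hess}) is that it is a multiple of $|V|^2$ which vanishes for $s=1$, $\epsilon=0$. This allows us to use $F$ without differentiating it.

\begin{lem}\label{locmin}
Let $(X,Y)$ be a local minimum of $Z_\epsilon$ on $\Sigma\times\Sigma$. If $\epsilon>0$, then $\min\{|X|^2,|Y|^2\}\le4n/\lambda$. If $\epsilon=0$, then $X\cdot N(X)=0$.
\end{lem}

\begin{proof}
The nonzero vectors $\xi$ and $\eta$ are normal to $\Sigma$ at $X$ and $Y$, so $\cR$ maps $T_X\Sigma$ isometrically onto $T_Y\Sigma$. The second derivative test in the directions $(V,s\cR V)$ gives
\[
A^\xi_X+c_sI\ge-s^2\,\cR^*A_Y^\eta .
\]
Applying $F$, and using (\ref{pucci}), oddness and (\ref{vec}), we obtain
\[
X\cdot\xi+s^2\,Y\cdot\eta\le 2n\,c_s/\lambda .
\]
If $\epsilon>0$, take $s=1$. By (\ref{scale}),
\[
\frac{|X|^2-4n/\lambda}{u(X)}+\frac{|Y|^2-4n/\lambda}{u(Y)}\le0 ,
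\]
which is the first assertion. If $\epsilon=0$, then (\ref{scale}) gives $(1-s^2)X\cdot\xi\le C(1-s)^2$ for all $s$. Letting $s\to1$ from both sides, we find $X\cdot\xi=0$.
\end{proof}

Until the end of the proof of Theorem \ref{two}, suppose that $D_1$ and $D_2$ are two distinct components of $\Sigma\cap\{h>0\}$. Their closures may touch along $\{h=0\}$. The next lemma shows that this does no harm.

\begin{lem}\label{cpt}
For all $M$ and $L$, the set
\[
K_{M,L}=\big\{(X,Y)\in D_1\times D_2:\ Z_0(X,Y)\le M,\ \min\{|X|,|Y|\}\le L\big\}
\]
is compact.
\end{lem}

\begin{proof}
Since $|h(X)-h(Y)|\le d$, the inequality $Z_0\le M$ implies
\begin{equation}\label{dh}
d\le C(M)\min\{h(X),h(Y)\}.
\end{equation}
So $K_{M,L}$ is bounded. Let $(X_k,Y_k)\in K_{M,L}$ converge to $(X_*,Y_*)\in\Sigma\times\Sigma$. If $h$ is positive at both limits, then $(X_*,Y_*)\in K_{M,L}$, because $D_1$ and $D_2$ are relatively closed in the half-space. Otherwise (\ref{dh}) gives $X_*=Y_*$ and $h(X_*)=0$.

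If $\nabla_\Sigma h(X_*)\ne0$, then $X_*$ has a neighborhood in $\Sigma$ in which $\{h>0\}$ is connected, which is impossible. If $\nabla_\Sigma h(X_*)=0$, use embeddedness to join $X_k$ to $Y_k$, for large $k$, by a path in $\Sigma$ of length at most $2|X_k-Y_k|$. This path contains a zero of $h$, and $|\nabla_\Sigma h|=o(1)$ along it. Thus $h(X_k)=o(|X_k-Y_k|)$, contrary to (\ref{dh}).
\end{proof}

\begin{prop}\label{att}
The function $Z_0$ attains a minimum $m$ on $D_1\times D_2$.
\end{prop}

\begin{proof}
For small $\epsilon>0$, the function $Z_\epsilon\ge Z_0$ is defined on a nonempty part of $D_1\times D_2$. Its sublevel set $\{Z_\epsilon\le M\}$ is a closed subset of $K_{M,1/\epsilon}$, so it has a minimum point $(X_\epsilon,Y_\epsilon)$. For each fixed $(X,Y)\in D_1\times D_2$,
\[
\limsup_{\epsilon\searrow0}Z_0(X_\epsilon,Y_\epsilon)\le\lim_{\epsilon\searrow0}Z_\epsilon(X,Y)=Z_0(X,Y).
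\]
Together with Lemma \ref{locmin}, this shows that the points $(X_\epsilon,Y_\epsilon)$ stay in one set $K_{M,L}$ as $\epsilon\searrow0$. Any limit point minimizes $Z_0$.
\end{proof}

Next we adapt Hopf's barrier argument to two points.

\begin{prop}\label{hopf}
For every $X\in D_1$ there is $Y\in D_2$ with $Z_0(X,Y)=m$.
\end{prop}

\begin{proof}
Let $E$ be the set of $X\in D_1$ with this property. It is nonempty, and it is closed in $D_1$ by Lemma \ref{cpt}. Suppose $E\neq D_1$. Since $D_1$ is connected, there is a chart $x$ of $D_1$ containing a ball $\{|x|\le\varrho\}$ which meets $E$ in a single point $X_0$, lying on its boundary. Let $B\subset D_1$ be a small closed coordinate ball about $X_0$ which avoids $x=0$. For $k\geq1$, set
\[
\varphi=\exp(-k|x|^2)-\exp(-k\varrho^2).
\]
On $(\partial B\cap\{|x|\le\varrho\})\times D_2$ we have $\inf Z_0>m$ by Lemma \ref{cpt}, while $\varphi<0$ on the rest of $\partial B$. So for small $\delta\in(0,1)$, the function $Z_0(X,Y)-\delta\varphi(X)$ is greater than $m$ on $\partial B\times D_2$. It takes the value $m$ at a point with $X=X_0$. Hence it attains its minimum over $B\times D_2$ at a point $(X,Y)$ with $X$ interior to $B$. This point lies in a compact set $K_{m+1,L}$ independent of $k$ and $\delta$, and so the constants $C$ below are independent of $k$ and $\delta$.

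At $(X,Y)$, the vector $\eta$ is normal to $\Sigma$, and the tangential part of $\xi$ is $\delta\nabla\varphi$. By (\ref{refl}), $|\xi|$ is bounded below. Thus there is a rotation $O$ of $\R^{n+1}$, with $|O-I|\le C\delta|\nabla\varphi|$, which carries $T_X\Sigma$ to the hyperplane orthogonal to $\xi$. Then $\cR O$ maps $T_X\Sigma$ isometrically onto $T_Y\Sigma$. By (\ref{hess}), the Euclidean second derivative of $Z_0$ vanishes in the direction $(OV,\cR OV)$. It is therefore at most $C\delta|\nabla\varphi||V|^2$ in the direction $(V,\cR OV)$, and the second derivative test gives
\[
A_X^\xi-\delta\nabla^2\varphi+C\delta|\nabla\varphi|I\ge-(\cR O)^*A^\eta_Y .
\]
By (\ref{pucci}), (\ref{vec}) and (\ref{scale}),
\[
\delta\cM(\nabla^2\varphi)-C\delta|\nabla\varphi|\le F(A^\xi_X)+F(A^\eta_Y)
=-\tfrac12\big(X\cdot\xi^\perp+Y\cdot\eta\big)=\tfrac\delta2X\cdot\nabla\varphi .
\]
So $\cM(\nabla^2\varphi)\le C|\nabla\varphi|$ at $X$. However, on $B$ we have
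\[
\cM(\nabla^2\varphi)\ge(C^{-1}k^2-Ck)\exp(-k|x|^2),\qquad|\nabla\varphi|\le Ck\exp(-k|x|^2).
\]
This is a contradiction if $k$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
By Proposition \ref{hopf} and Lemma \ref{locmin}, the position vector is tangent to $D_1$ everywhere. By symmetry the same holds for $D_2$. Being relatively closed in the half-space, both are invariant under dilations. Take any $(X,Y)\in D_1\times D_2$. Since $Z_0$ is scale invariant, the points $(tX,tY)$, $0<t\le1$, lie in one set $K_{M,L}$. They converge to $(0,0)\notin D_1\times D_2$ as $t\searrow0$, which contradicts Lemma \ref{cpt}.

If $\Sigma$ had two components, some half-space $\{X\cdot e>0\}$ would meet both, so $\Sigma$ is connected. The last assertion follows because a union of two disjoint properly embedded $f$ self-shrinkers would again be one.
\end{proof}

We conclude this section with a statement for arbitrary genus. The argument follows Lawson's for minimal surfaces \cite{L}; for the MCF see \cite{MW}.

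\begin{prop}[Unknottedness]
Suppose that $\Sigma$ is compact, and let $W$ be the closure of a component of $\R^{n+1}\setminus\Sigma$. Then $\pi_1(\Sigma)\to\pi_1(W)$ is onto. If $n=2$, then $\Sigma$ is a standard Heegaard surface in $\R^3\cup\{\infty\}$.
\end{prop}

\begin{proof}
If the map is not onto, the universal cover of $W$ has disconnected boundary. As $\Sigma$ is compact and has a collar, there is a shortest path among those joining two different boundary components. Its interior misses the boundary, so it projects to a segment meeting $\Sigma$ orthogonally at its ends $X\neq Y$. Then $(X,Y)$ is a local minimum of $|X-Y|$ on $\Sigma\times\Sigma$. The second derivative test in the directions $(V,V)$ gives $A^\omega_X\ge A_Y^\omega$, and (\ref{vec}) gives $d=(X-Y)\cdot\omega\le0$, a contradiction. Finally, a closed connected surface in $S^3$ whose fundamental group surjects onto those of both sides is a standard Heegaard surface (see \cite{L}).
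\end{proof}

\section{Positivity of the speed and classification of $f$ self-shrinkers of genus zero}

In this section $n=2$, $f$ is odd, and $\Sigma$ is a properly embedded $f$ self-shrinker, which is connected by Theorem \ref{two}. Symmetry and oddness give $f(\kappa,-\kappa)=0$. So by (\ref{ell}), $f$ and $H$ have the same sign, and
\begin{equation}\label{fH}
\lambda|H|\le|f|\le\lambda^{-1}|H| .
\end{equation}
Since $F$ need not be differentiable at $0$, we first record the regularity that we use.

\begin{lem}\label{reg}
Let the graph of a $C^2$ function over a disk satisfy $F(A)=(b+cX)\cdot N$, where $b\in\R^3$ and $c\in\R$. Then on each smaller disk the function is $C^{2,\alpha}$. The exponent and the norm are controlled by $\lambda$, the two disks, and bounds for $|b|$, $|c|$ and the $C^2$ norm. The graph is smooth where $A\ne0$.
\end{lem}

\begin{proof}
The equation is locally Lipschitz in all its arguments, and uniformly elliptic by (\ref{pucci}). Hence the difference quotients of the function are bounded solutions of equations $a^{ij}\partial_{ij}v=O(1)$ with uniformly elliptic $a^{ij}$. In two variables, such solutions obey an interior $C^{1,\alpha}$ estimate which requires no continuity of the coefficients \cite[Theorem 12.4]{GT}. This gives the $C^{2,\alpha}$ bound. Where $A\neq0$ the equation is smooth, and Schauder theory applies.
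\end{proof}

\begin{prop}\label{star}
If $\Sigma$ has genus zero, then either it is a plane through the origin or $X\cdot N$ vanishes nowhere.
\end{prop}

\begin{proof}
Suppose $X\cdot N=0$ at $X_0$. Let $e=N(X_0)$ and $h=X\cdot e$, so that $h$ and $\nabla h$ vanish at $X_0$. We have $\Delta_\Sigma h=H\,N\cdot e$ and $(X\cdot N)(N\cdot e)=h-X\cdot\nabla h$. By (\ref{fH}) and (\ref{shr}),
\[
|\Delta_\Sigma h|\le\frac1{2\lambda}\big(|h|+|X||\nabla h|\big).
\]
By Lemma \ref{reg}, $\Sigma$ has $C^{2,\alpha}$ isothermal coordinates. The theorem of Hartman and Wintner \cite{HW} now says that either $h\equiv0$ on the connected surface $\Sigma$, or
\[
h=\operatorname{Re}(cz^k)+o(|z|^k),\qquad c\ne0,\quad k\ge2,
\]
in an isothermal coordinate $z$ centered at $X_0$. In the first case $\Sigma$ is a plane.

In the second case there are four short segments issuing from $X_0$ on which, in cyclic order, $h$ has the signs $+,-,+,-$. By Theorem \ref{two}, the outer ends of the positive segments can be joined in $\Sigma\cap\{h>0\}$, and those of the negative segments in $\Sigma\cap\{h<0\}$. We get two loops which meet only at $X_0$ and cross there. This is impossible in genus zero.
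\end{proof}

From now on assume that $X\cdot N$ vanishes nowhere, and choose $N$ so that
\begin{equation}\label{fpos}
f=-\tfrac12X\cdot N>0 .
\end{equation}
Then $H>0$, $\Sigma$ is smooth, and $|X|$ has a positive lower bound. Let $F^{ij}$ and $\ddot F$ denote the first and second derivatives of $F$ at $A$, and put
\[
\cL=F^{ij}\nabla_i\nabla_j-\tfrac12X\cdot\nabla,\qquad Q=f_1\kappa_1^2+f_2\kappa_2^2>0 .
\]
Differentiating (\ref{shr}) gives $\nabla f=\frac12A(X^\top)$ and $\nabla^2f=\frac12\nabla_{X^\top}A+\frac12A-fA^2$. We combine these with $F^{ij}A_{ij}=f$, the Codazzi equations, and Simons' identity in the form
\[
\nabla_i\nabla_jf=F^{kl}\nabla_k\nabla_lA_{ij}+\ddot F(\nabla_iA,\nabla_jA)+QA_{ij}-f(A^2)_{ij}
\]
(see \cite{A1}). The result is
\begin{gather}
\cL|X|^2=2(f_1+f_2)-|X|^2,\qquad \cL N=-QN,\qquad\cL f=(\tfrac12-Q)f,\label{ids}\\
\cL A_{ij}=(\tfrac12-Q)A_{ij}-\ddot F(\nabla_iA,\nabla_jA).\label{simons}
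\end{gather}

The next two lemmas allow us to use the maximum principle without any hypothesis at infinity.

\begin{lem}\label{liou}
Let $\Psi$ be continuous on $\Sigma$, with $\Psi\le C|X|^l$ for some $l\geq0$. Suppose that for some $c$ the set $\{\Psi>c\}$ is nonempty, and that $\Psi$ is smooth and satisfies $\cL\Psi\ge0$ there. Then $\Psi$ attains its supremum.
\end{lem}

\begin{proof}
Fix $j>l/2$. By (\ref{ids}), $\cL|X|^{2j}<0$ outside a compact set $K$. For small $\delta>0$, the function $\Psi-\delta|X|^{2j}$ attains a maximum greater than $c$. At a maximum point we have $\delta\cL|X|^{2j}\ge\cL\Psi\ge0$, so that point lies in $K$. Let $\delta\searrow0$.
\end{proof}

\begin{lem}\label{growth}
There is a constant $C$ such that $f\ge C^{-1}|X|^{-2}$ and $|A|\le C|X|$ on $\Sigma$.
\end{lem}

\begin{proof}
By (\ref{ids}), we have $(\cL-\frac12)f\le0$ everywhere, and $(\cL-\frac12)|X|^{-2}\ge0$ where $|X|^2\ge8/\lambda$. Choose $c>0$ so that $f-c|X|^{-2}>0$ on the compact set $\Sigma\cap\{|X|^2\le8/\lambda\}$. This function has nonnegative lower limit at infinity and cannot have a negative minimum. This proves the first estimate.

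Suppose that $|A|(X_k)/|X_k|\to\infty$; then $|X_k|\to\infty$. Let $Y_k$ maximize $(1-|Y-X_k|)|A|(Y)$ on $\Sigma\cap\bar B_1(X_k)$, and set $\Lambda_k=|A|(Y_k)\ge|A|(X_k)$. The surfaces $\Lambda_k(\Sigma-Y_k)$ have $|A|=1$ at the origin and $|A|\le2$ in balls whose radii tend to infinity. They satisfy
\[
F(A)=-\tfrac12\big(\Lambda_k^{-1}Y_k+\Lambda_k^{-2}X\big)\cdot N>0,\qquad\Lambda_k^{-1}Y_k\to0 .
\]
By Lemma \ref{reg}, a subsequence converges in the pointed $C^2$ sense to a complete, connected, oriented immersed surface with $f=0$ and with $|A|=1$ at the base point. By (\ref{fH}) the limit is minimal. We may assume $Y_k/|Y_k|\to e$, and then $N\cdot e\le0$ on the limit. This contradicts Osserman's theorem \cite{O} that the Gauss image of a complete non-flat minimal surface in $\R^3$ is dense.
\end{proof}

Order the principal curvatures so that $\sigma=\kappa_2-\kappa_1\ge0$. On the open set $\{\sigma>0\}$, define
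\[
w=\log(\sigma/f),\qquad (k_1,k_2)=(\kappa_1,\kappa_2)/\sigma .
\]
Then $k_2=k_1+1$ and $f(k_1,k_1+1)=\exp(-w)$. So $k_1>-\frac12$ is a function of $w$, with
\[
\frac{dk_1}{dw}=-\beta,\qquad\beta=\frac{\exp(-w)}{f_1+f_2}>0 .
\]
It vanishes exactly at $w_0=-\log f(0,1)$. In a principal orthonormal frame, put
\[
p=\nabla_1A_{12}=\nabla_2\kappa_1,\qquad q=\nabla_2A_{12}=\nabla_1\kappa_2 .
\]

\begin{lem}\label{pinch}
On $\{\sigma>0\}$ there is a locally bounded function $b$ such that
\begin{equation}\label{w1}
\cL w\ge4\lambda\,\frac{p^2+q^2}{\sigma^2}-b|\nabla w| .
\end{equation}
Moreover, for each $w_1>w_0$ there is a constant $C$ such that
\begin{equation}\label{w2}
\cL w\ge-C|\nabla w|^2\qquad\text{on }\{w>w_1\}.
\end{equation}
\end{lem}

\begin{proof}
Recall (see \cite{A1}) that
\[
\ddot F(B,B)=\sum_{i,j}f_{ij}B_{ii}B_{jj}+2\,\frac{f_2-f_1}{\sigma}B_{12}^2 ,
\]
where $f_{ij}=\partial_i\partial_jf$. The second variation formula for simple eigenvalues gives
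\[
\cL\sigma=(\cL A)_{22}-(\cL A)_{11}+\frac4\sigma(f_1p^2+f_2q^2).
\]
By (\ref{simons}), it follows that
\[
\frac{\cL\sigma}\sigma=\tfrac12-Q+2(f_1+f_2)\frac{p^2+q^2}{\sigma^2}+\mathcal E,
\]
where $\mathcal E=\sigma^{-1}\sum_{i,j}f_{ij}\,(\nabla_1\kappa_i\nabla_1\kappa_j-\nabla_2\kappa_i\nabla_2\kappa_j)$. Subtracting the equation for $\log f$, we get
\begin{equation}\label{Lw}
\cL w=2(f_1+f_2)\frac{p^2+q^2}{\sigma^2}+\mathcal E-2F^{ij}\nabla_i\log\sigma\,\nabla_jw+F^{ij}\nabla_iw\nabla_jw .
\end{equation}
Now
\begin{equation}\label{dk}
\sigma^{-1}\nabla\kappa_i=k_i\nabla\log\sigma-\beta\nabla w ,
\end{equation}
and $\sum_jf_{ij}\kappa_j=0$ by homogeneity. Therefore
\[
\mathcal E=\beta^2\big((\nabla_1w)^2-(\nabla_2w)^2\big)\sum_{i,j}f_{ij}(k_1,k_2),
\]
and (\ref{w1}) follows.

On $\{w>w_1\}$ we have $-\frac12<k_1\le-c$ for some $c>0$, and $\frac12<k_2<1$. Thus $\beta$ and $f_{ij}(k_1,k_2)$ are bounded, and $|\mathcal E|\le C|\nabla w|^2$. Applying (\ref{dk}) to $p=\nabla_2\kappa_1$ and $q=\nabla_1\kappa_2$, we also find
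\[
|\nabla\log\sigma|\le C\Big(\frac{|p|+|q|}\sigma+|\nabla w|\Big).
\]
Now (\ref{w2}) follows from (\ref{Lw}) and the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{pos}
Under (\ref{fpos}), $\Sigma$ is the sphere or one of the cylinders in Theorem \ref{main}.
\end{prop}

\begin{proof}
We first show that $\sigma/f$ attains its supremum. There are three cases.

Suppose $\kappa_1<0$ somewhere, and choose $w_0<w_1<\sup w$. By (\ref{w2}), for large $l$ the function $\Psi=(\sigma/f)^l=\exp(lw)$ satisfies $\cL\Psi\ge0$ on $\{w>w_1\}$. By Lemma \ref{growth}, $\Psi\le C|X|^{3l}$. So Lemma \ref{liou} applies.

If $\kappa_1\ge0$ everywhere and $\kappa_1=0$ at some point, then $w\le w_0$, with equality at that point.

If $\kappa_1>0$ everywhere, it suffices to show that $\Sigma$ is compact. By the Hadamard--Stoker theorem \cite{S}, a complete connected surface of positive curvature bounds a convex body. If this body were unbounded, it would contain a ray, with direction $e$ say, and then $N\cdot e\ge0$ on $\Sigma$. By (\ref{ids}), $\cL(-N\cdot e)\ge0$. Lemma \ref{liou} and the strong maximum principle would make $N\cdot e$ constant. This is impossible, as the Gauss map is a local diffeomorphism.

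If the maximum of $\sigma/f$ is zero, then $\Sigma$ is totally umbilic with $H>0$. It is thus a round sphere, and (\ref{shr}) fixes its center and radius.

If the maximum is positive, then (\ref{w1}) and the strong maximum principle show that $\sigma/f$ is constant on $\Sigma$ and $p=q=0$. Since $\nabla_iA_{12}=-\sigma\,\nabla_ie_1\cdot e_2$, the principal frame $\{e_1,e_2\}$ is parallel. Hence $\Sigma$ is intrinsically flat, $\kappa_1=0$, and $e_1$ is constant in $\R^3$. So $\Sigma=\gamma\times\R$, where $\gamma$ is a properly embedded plane curve whose curvature satisfies $c\kappa=-\frac12X\cdot N>0$, with $c=f(0,1)$. Along $\gamma$, the quantity $\kappa\exp(-|X|^2/(4c))$ is a positive constant, while $\kappa\le|X|/(2c)$. So $\gamma$ is bounded, and hence closed. By \cite{AL}, an embedded closed self-shrinking curve is a circle. Its center and radius are again fixed by (\ref{shr}).
\end{proof}

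\begin{proof}[Proof of Theorem \ref{main}]
Combine Proposition \ref{star} with Proposition \ref{pos}.
\end{proof}

\section{Non-round self-shrinking spheres for curvature functions which are not odd}

Let $f=f_0+\varepsilon g$ be as in Theorem \ref{fail}, and define
\[
f^+=f,\qquad f^-(\kappa)=-f(-\kappa),\qquad\rho_\pm=\sqrt{2f^\pm(1,1)} .
\]
For $\varepsilon$ in a small interval $[0,\varepsilon_0]$, both $f^\pm$ are curvature functions satisfying (\ref{ell}) with a common $\lambda$. Reversing the normal turns an $f^-$ self-shrinker into an $f$ self-shrinker. There are thus two round $f$ self-shrinkers, with opposite orientations. Their radii agree at $\varepsilon=0$ and satisfy $\rho_+>\rho_-$ for $\varepsilon>0$. We shall join them by one neck.

Consider a surface of revolution whose profile curve $(r,z)$ has unit tangent $(\cos\theta,\sin\theta)$ and normal $N=(-\sin\theta,\cos\theta)$. It is an $f^\pm$ self-shrinker if
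\begin{equation}\label{arc}
f^\pm\Big(\frac{d\theta}{d\ell},\frac{\sin\theta}r\Big)=\tfrac12(r\sin\theta-z\cos\theta),
\end{equation}
where $\ell$ is arclength. By (\ref{ell}), this is a locally Lipschitz system for $(r,z,\theta)$ on $\{r>0\}$. For a radial graph, write
\[
(r,z)=R\,(\sin\phi,-\cos\phi),\qquad R=\rho_\pm e^{v(\phi)},\qquad\tan\psi=v',\qquad|\psi|<\tfrac\pi2 .
\]
Then $\theta=\phi-\psi$, and (\ref{arc}) becomes
\begin{equation}\label{rad}
f^\pm\big(1-\psi',\,1-\cot\phi\tan\psi\big)=f^\pm(1,1)\,e^{2v}.
\end{equation}

For both signs and all $\varepsilon$, the linearization at $v=0$ is $P''+\cot\phi\,P'+4P=0$, that is, $(\Delta_{S^2}+4)P=0$. Let $P\not\equiv0$ be a solution which is regular at $\phi=0$. Since $4$ is not an eigenvalue of $-\Delta_{S^2}$, $P$ has a logarithmic singularity at $\phi=\pi$. Put $s=\pi-\phi$, and normalize $P$ so that
\begin{equation}\label{P}
P=\log(1/s)+O(1),\qquad P'=1/s+O(1)\qquad\text{as }s\searrow0 .
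\end{equation}

On a small cap $\{\phi\le\phi_0\}\subset S^2$, the Dirichlet problem for $\Delta_{S^2}+4$ is uniquely solvable. For small $|t|$, the implicit function theorem gives a unique small radial graph $v$ over the cap which is an $f^\pm$ self-shrinker and has boundary value $tP(\phi_0)$. It is smooth, depends smoothly on $(t,\varepsilon)$, and is rotationally symmetric by uniqueness. We continue it by (\ref{rad}). For each fixed $s_1>0$,
\begin{equation}\label{lin}
v=tP+O(t^2)\quad\text{in }C^1[0,\pi-s_1]\quad\text{as }t\to0,
\end{equation}
uniformly in $\varepsilon$. Put $y=(\operatorname{sgn}t)\,v$ and $\chi=(\operatorname{sgn}t)\,\psi$.

\begin{lem}\label{fold}
There is $t_0>0$ such that the following holds for both signs, for $0<|t|\le t_0$ and for $\varepsilon\in[0,\varepsilon_0]$. The radial graph ends at a point with $s=s_*\in(0,\frac\pi2)$, $y=y_*>0$ and $\chi=\frac\pi2$, and $y<y_*$ before that point. The pair $(s_*,y_*)$ is continuous in $(t,\varepsilon)$, and tends to $(0,0)$ as $t\to0$, uniformly in $\varepsilon$.
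\end{lem}

\begin{proof}
Subtract $f^\pm(1,1)$ from both sides of (\ref{rad}). As long as $|y|\le1$, we get
\begin{equation}\label{ode}
a\chi'=b\cot s\tan\chi-cy,\qquad y'=\tan\chi ,
\end{equation}
where $a,b\in[\lambda,\lambda^{-1}]$ and $0<c\le C_0$, with $C_0$ a fixed constant. Let $\mu=\lambda^2/2$. Take $s_1$ so small that $\lambda\cot s_1>4C_0s_1$ and $\pi\tan s_1<\mu$, and let $y_1,\chi_1$ be the values at $s=s_1$. By (\ref{P}) and (\ref{lin}), if first $s_1$ and then $|t|$ is small enough, we have $y\le y_1$ on $[0,\pi-s_1]$ and
\begin{equation}\label{init}
0<y_1<\tfrac12,\qquad4C_0y_1<\lambda\cot s_1\tan\chi_1 .
\end{equation}

Continue the solution from $s=s_1$ as long as
\begin{equation}\label{boot}
0<y<1,\qquad2C_0y<\lambda\cot s\tan\chi .
\end{equation}
On this range, (\ref{ode}) gives
\begin{equation}\label{chi}
\chi'\ge\mu\cot s\tan\chi .
\end{equation}
So $\chi$ and $y$ are strictly increasing, and $dy/d\chi\le\mu^{-1}\tan s_1$. Consequently
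\begin{equation}\label{yb}
y\le y_1+s_1\tan\chi,\qquad y\le y_1+\frac\pi{2\mu}\tan s_1 .
\end{equation}
By (\ref{init}), (\ref{yb}) and the choice of $s_1$, the inequalities (\ref{boot}) persist as long as the radial graph exists. By (\ref{chi}), $(\sin s)^\mu\sin\chi$ is nondecreasing in $\phi$, so $s$ stays away from zero. The graph must therefore end with $\chi\nearrow\frac\pi2$ at some $s_*\in(0,s_1)$, and $y<y_*$ before that point.

The curve continues through this point as a solution of (\ref{arc}). Since $d\phi/d\ell=R^{-1}\cos\chi$, (\ref{chi}) gives $d\chi/d\ell\ge\mu R^{-1}\cot s_*>0$ there. Hence the point depends continuously on $(t,\varepsilon)$. Finally, $s_1$ can be taken arbitrarily small as $t\to0$, so the last assertion follows from $s_*<s_1$, (\ref{lin}) and (\ref{yb}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{fail}]
For $\tau\in(0,t_0]$, apply Lemma \ref{fold} to $f^+$ with $t=-\tau$, and to $f^-$ with $t=\tau$. In the coordinates $(s,R)$, the two endpoints are
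\[
\Gamma_+(\tau)=\big(s_*^+,\ \rho_+e^{-y_*^+}\big),\qquad\Gamma_-(\tau)=\big(s_*^-,\ \rho_-e^{y_*^-}\big).
\]
With $\Gamma_\pm(0)=(0,\rho_\pm)$, they are continuous in $(\tau,\varepsilon)\in[0,t_0]\times[0,\varepsilon_0]$. Fix $\bar s>0$ smaller than all the values of $s^\pm_*$ at $\tau=t_0$. By compactness, there is $c>0$ such that $y_*^\pm\ge c$ whenever $s_*^\pm=\bar s$. Let $\varepsilon>0$ be so small that $\rho_+e^{-c}<\rho_-e^{c}$, and stop each path $\Gamma_\pm$ when it first reaches $s=\bar s$.

Both paths cross the strip $0\le s\le\bar s$. The path $\Gamma_+$ starts above $\Gamma_-$ and ends below it. So they meet at some point $(s_*,R_*)$, and $s_*>0$ because $\rho_+\ne\rho_-$.

We now have two radial graphs which start on the negative $z$-axis and end at the same point. By Lemma \ref{fold}, apart from this point the first lies in $\{R>R_*\}$ and the second in $\{R<R_*\}$. The first arrives heading directly towards the origin, and the second heading directly away from it. Traverse the second backwards. This reverses its normal, so it then solves (\ref{arc}) for $f^+=f$, and it starts with the same $(r,z,\theta)$ with which the first ends (with $\theta$ taken mod $2\pi$). The union is thus a single embedded solution of (\ref{arc}), which meets the axis only at its two ends.

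Its rotation is an embedded $f$ self-shrinker diffeomorphic to $S^2$. It is smooth because $A\neq0$ everywhere: $f\ne0$ away from the junction, and $\sin\theta\ne0$ at the junction. It is not round, because $f=-\frac12X\cdot N$ changes sign at the junction.
\end{proof}

\begin{thebibliography}{CHHW}

\bibitem[AL]{AL} U. Abresch and J. Langer, \emph{The normalized curve shortening flow and homothetic solutions}, J. Differential Geom. 23 (1986).

\bibitem[ASZ]{ASZ} H. Alencar, G. Silva Neto and D. Zhou, \emph{Hopf type theorems for self-similar solutions of curvature flows in $\R^3$}, arXiv:2009.10494.

\bibitem[A1]{A1} B. Andrews, \emph{Contraction of convex hypersurfaces in Euclidean space}, Calc. Var. Partial Differential Equations 2 (1994).

\bibitem[A2]{A2} B. Andrews, \emph{Moving surfaces by non-concave curvature functions}, Calc. Var. Partial Differential Equations 39 (2010).

\bibitem[ALM1]{ALM1} B. Andrews, M. Langford and J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).

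\bibitem[ALM2]{ALM2} B. Andrews, M. Langford and J. McCoy, \emph{Convexity estimates for surfaces moving by curvature functions}, J. Differential Geom. 99 (2015).

\bibitem[B]{B} S. Brendle, \emph{Embedded self-similar shrinkers of genus $0$}, Ann. of Math. 183 (2016).

\bibitem[CCMS]{CCMS} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. 237 (2024).

\bibitem[CHHW]{CHHW} K. Choi, R. Haslhofer, O. Hershkovits and B. White, \emph{Ancient asymptotically cylindrical flows and applications}, Invent. Math. 229 (2022).

\bibitem[CM]{CM} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).

\bibitem[D]{D} G. Drugan, \emph{An immersed $S^2$ self-shrinker}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[GLW]{GLW} S. Gao, H. Li and X. Wang, \emph{Self-similar solutions to fully nonlinear curvature flows by high powers of curvature}, arXiv:2011.04200.

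\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[G]{G} S.-H. Guo, \emph{Uniqueness of self-shrinkers to the degree-one curvature flow with a tangent cone at infinity}, arXiv preprint, April 2016.

\bibitem[HW]{HW} P. Hartman and A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953).

\bibitem[H]{H} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem[L]{L} H. B. Lawson, \emph{The unknottedness of minimal embeddings}, Invent. Math. 11 (1970).

\bibitem[M]{M} J. McCoy, \emph{Self-similar solutions of fully nonlinear curvature flows}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 10 (2011).

\bibitem[MW]{MW} A. Mramor and S. Wang, \emph{On the topological rigidity of compact self-shrinkers in $\R^3$}, Int. Math. Res. Not. (2020).

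\bibitem[NZ]{NZ} K. Naff and J. J. Zhu, \emph{Half-space intersection properties for minimal hypersurfaces}, arXiv:2401.09669.

\bibitem[O]{O} R. Osserman, \emph{Proof of a conjecture of Nirenberg}, Comm. Pure Appl. Math. 12 (1959).

\bibitem[R]{R} A. Ros, \emph{A two-piece property for compact minimal surfaces in a three-sphere}, Indiana Univ. Math. J. 44 (1995).

\bibitem[S]{S} J. J. Stoker, \emph{\"Uber die Gestalt der positiv gekr\"ummten offenen Fl\"achen im dreidimensionalen Raume}, Compositio Math. 3 (1936).

\bibitem[W]{W} L. Wang, \emph{Uniqueness of self-similar shrinkers with asymptotically conical ends}, J. Amer. Math. Soc. 27 (2014).

\end{thebibliography}

\end{document}
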